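\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jo}{\langle v_0\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title[Large solutions of the Landau equation in domains]{Large solutions of the Landau equation in domains: well-posedness and optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

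\begin{abstract}
We consider the Landau equation with $-3\le\gamma\le0$, and the Landau--Fermi--Dirac equation with Coulomb potential, in an arbitrary smooth bounded domain of $\R^3$ with specular reflection. For initial data of any size, without vacuum, we prove:
\begin{itemize}
\item There is a unique solution, and it is classical up to the boundary: $C^\infty$ in $t$, $C^{1,2/3}$ in $x$ and $C^{4,1}$ in $v$.
\item For $\gamma>-2$ it exists as long as its mass and energy densities are bounded. For the Coulomb potential it exists as long as it is bounded, so in the Fermi--Dirac case it is global.
\item In every domain, the generic solution is not more regular than this.
\end{itemize}
This extends the conditional regularity theory of the Landau equation to a container, where $C^\infty$ estimates turn out to be false.
\end{abstract}
\maketitle

\section{Introduction}

The Landau equation is the basic kinetic model of a collisional plasma. For a density $f(t,x,v)\ge0$ in a smooth bounded domain $\Omega\subset\R^3$ it reads
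\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f):=\nabla_v\cdot\big(A[f(1-\hbar f)]\nabla_vf-b[f]f(1-\hbar f)\big),
\end{equation}
where, with convolutions taken in $v$,
\[
A[g]=\big(|z|^{\gamma}(|z|^2I-z\otimes z)\big)*g,\qquad b[g]=\nabla_v\cdot A[g],\qquad c[g]=-\nabla_v\cdot b[g].
\]
Thus $c[g]=2(\gamma+3)|z|^\gamma*g$ if $\gamma>-3$, and $c[g]=8\pi g$ in the Coulomb case $\gamma=-3$. Throughout the paper we are in one of two situations:
\[
\hbar=0,\ \ -3\le\gamma\le0\quad\text{(Landau)},\qquad\quad \hbar=1,\ \ \gamma=-3\quad\text{(Landau--Fermi--Dirac)}.
\]
With $\nu_x$ the inner unit normal, we impose \emph{specular reflection}:
\begin{equation}\label{sr}
f(t,x,v)=f(t,x,v-2(v\cdot\nu_x)\nu_x)\qquad\text{for }x\in\partial\Omega.
\end{equation}

Without boundaries there is a well developed theory of large solutions. For moderately soft potentials they stay smooth as long as the macroscopic densities are bounded \cite{CSS,GIMV,HS,HST}; see \cite{IS} for the Boltzmann equation without cutoff. For the Coulomb potential it suffices that $f$ stays bounded \cite{GH1,GHS}, and Golding and Henderson \cite{GH2} recently obtained global smooth solutions in the Fermi--Dirac case. Such estimates are also the input of the Desvillettes--Villani approach to relaxation \cite{DV}, which assumes that $f$ is $C^\infty$ up to the boundary.

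In a domain, the state of the art is as follows.
\begin{itemize}
\item Solutions of the Landau equation have been constructed near a Maxwellian: see \cite{GHJO,DGY} for \eqref{sr}, and \cite{CM,OW,KS} for other boundary conditions. For \eqref{sr}, these works give H\"older continuity up to the wall, but not $C^1$ regularity in $x$.
\item For \emph{linear} kinetic Fokker--Planck equations, solutions are H\"older continuous \cite{Sil22,Zhu}. Ros-Oton and Weidner \cite{RW} found the optimal class $C^{4,1}_\ell$ for \eqref{sr}. Other boundary conditions are treated in \cite{KW1,KW2}.
\item For large solutions of the Boltzmann equation without cutoff there is a conditional $L^\infty$ bound \cite{OS}.
\end{itemize}
The extension of the conditional regularity theory to domains is stated as an open problem in \cite{Sil23}, and again in \cite{KW2}. For the Landau equation it amounts to the following.
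\[
\begin{array}{c}
\textit{Do large solutions of \eqref{eq}--\eqref{sr} exist, and are they classical up to the wall}\\
\textit{for as long as the macroscopic densities are controlled? Are they $C^\infty$?}
\end{array}
\]

\subsection{Main results}

A function is \emph{rapidly decreasing} if $N_k(g):=\sup\jv^k|g|<\infty$ for all $k$, where $\jv=(1+|v|^2)^{1/2}$. We call $f_0$ \emph{admissible} if $f_0$, $\nabla_{x,v}f_0$ and $D_v^2f_0$ are continuous and rapidly decreasing on $\overline\Omega\times\R^3$, if $f_0$ satisfies \eqref{sr}, and if
\[
f_0\ge e^{-\omega\jv^2}\ \text{ for some }\omega>0,\qquad \hbar f_0\le1.
\]
No smallness is required of $f_0$, and no convexity of $\Omega$. Solutions are understood in the sense of Definition \ref{def}.

\begin{theorem}\label{thm1}
For every admissible $f_0$, problem \eqref{eq}--\eqref{sr} has a unique maximal solution, defined on some interval $[0,T_*)$. For $t>0$ it is $C^\infty$ in the interior, and up to the boundary it is $C^\infty$ in $t$, $C^{1,2/3}$ in $x$ and $C^{4,1}$ in $v$. If $T_*<\infty$, then:
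\begin{itemize}
\item[(a)] for $-2<\gamma\le0$, \ $\sup_{t<T_*}\sup_x\int(1+|v|^2)f\,dv=\infty$;
\item[(b)] for $-3<\gamma\le-2$, \ $\sup_{t<T_*}\sup_x\big(\|f\|_{L^1_v}+\|f\|_{L^\infty_v}\big)=\infty$;
\item[(c)] for $\gamma=-3$, \ $\int_0^{T_*}\|f(t)\|_{L^\infty}\,dt=\infty$.
\end{itemize}
\end{theorem}

Since $f\le1$ when $\hbar=1$, part (c) has an unconditional consequence.

\begin{corollary}\label{cor1}
In every smooth bounded domain, the Landau--Fermi--Dirac equation with Coulomb potential and specular reflection has a unique global solution for all admissible data. It is classical up to the boundary for all $t>0$.
\end{corollary}

The exponents in Theorem \ref{thm1} are those of the linear theory \cite{RW}. They cannot be improved for the nonlinear equation, in any domain.

\begin{theorem}\label{thm2}
Among the admissible data that are smooth with rapidly decreasing derivatives, there is an open and dense set for which, at all small times $t>0$, the solution is not $C^5$ in $v$, and not $C^{1,\frac23+\eps}$ in $x$ for any $\eps>0$.

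The same failure occurs at some positive time for data $f_0=\mu+\varphi$, where $\mu=(\hbar+e^{|v|^2})^{-1}$ is an equilibrium and $\varphi\in C_c^\infty(\Omega\times\R^3)$ is arbitrarily small in $L^\infty$.
\end{theorem}

Hence, for the Landau equation with specular reflection, a smoothness hypothesis as in \cite{DV} is generically false, even though solutions are classical.

Our results do not decide whether $T_*$ can be finite when $\hbar=0$. We do not treat vacuum in the data or hard potentials, and in (b), (c) we have not tried to reach the $L^p_v$ criteria of \cite{SS}. Unlike in the linear case, we do not claim $C^\infty$ regularity at non-grazing boundary points: the coefficients there are averages of $f$ over all velocities, including the grazing ones.

\subsection{Regularity estimates for weak solutions}

Near the wall, let $y$ be the distance to $\partial\Omega$, let $w$ be the normal velocity, and let $\xi=(t,x',v')$ collect the remaining variables. The grazing set is $\{y=w=0\}$, and we put $\varrho=|w|+y^{1/3}$.

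Let $\cT(y,w)$ be the Tricomi solution of \cite[Section 3.2]{RW}, suitably normalized. It is smooth in $\{y\ge0\}\setminus\{0\}$, satisfies $\cT(r^3y,rw)=r^5\cT(y,w)$, and
\begin{equation}\label{tricomi}
w\partial_y\cT-\partial_w^2\cT=w^3,\qquad \cT(0,w)=c_1|w|^5,\qquad \cT(y,0)=c_2y^{5/3},\qquad c_1c_2\ne0.
\end{equation}

\begin{theorem}\label{thm3}
Let $f$ be a solution on $[0,T]$, and let $[t_0,t_1]\subset(0,T)$. Then $f\in C^\infty((0,T)\times\Omega\times\R^3)$, and on $[t_0,t_1]\times\overline\Omega\times\R^3$ we have, for all $k,m\ge0$,
\begin{equation}\label{main}
\|\jv^k\partial_t^mf\|_{C^{1,2/3}}+\sum_{l\le5}\|\jv^kD_v^l\partial_t^mf\|_{L^\infty}\le C.
\end{equation}
Moreover, for some $\delta>0$, near the grazing set
\begin{equation}\label{exp}
f=\sum_{3j+l\le5}p_{jl}(\xi)\,y^jw^l+\tau(\xi)\,\cT(a_0(\xi)y,w)+O(\varrho^{5+\delta}),
\end{equation}
where $p_{jl}$, $\tau$ and $a_0>0$ are smooth. The constant $C$ depends only on $k,m,t_0,t_1,T,\Omega,\gamma$, the ellipticity constant $\lambda$ in \eqref{nd}, and finitely many $N_j(f)$.
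\end{theorem}

\begin{corollary}[Conditional regularity]\label{cor2}
Let $\hbar=0$ and $-2<\gamma\le0$. Assume that, for all $(t,x)$,
\[
\int f\,dv\ge m_0>0,\qquad \int\jv^2f\,dv\le E,\qquad \int f\log f\,dv\le H.
\]
Then the constant in \eqref{main} depends on $f$ only through $m_0,E,H$ and finitely many $N_j(f(0))$.
\end{corollary}

\subsection{Strategy of the proof}

The estimates of \cite{RW} cannot simply be iterated. They require coefficients that are better than $C^1$ in $x$, and their constants depend on the ellipticity in an unspecified way. Here the ellipticity degenerates as $|v|\to\infty$, and the coefficients at any one velocity see the whole unbounded grazing set. We therefore argue differently.

We first reflect $f$ across the wall, as in \cite{GHJO,DGY,Sil22}. The curvature then produces a discontinuous drift, which blocks differentiation in $y$. It does not block the vector fields
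\[
\partial_t,\quad\partial_{x'},\quad\partial_{v'},\quad y\partial_y,\quad w\partial_w,
\]
and these also act well on the Landau kernel. We show that $f$ is infinitely differentiable along them. This is conormal regularity, familiar from the analysis of corner singularities. The proof uses increments, as in \cite{IS}, and the anisotropic cylinders of \cite{CSS}.

The variables $\xi$ are now parameters, and we are left with an equation in the two variables $(y,w)$. Its diffusion coefficient is a scalar, so the dependence on the ellipticity follows by scaling. We expand $f$ at $y=w=0$, gaining one order at a time. Conormal regularity lets us differentiate each expansion and pass it to the nonlocal coefficients. The iteration stops at order five, where $\cT$ appears.

For Theorem \ref{thm2}, we compute $\tau$ at zero velocity in terms of the curvature and the linearized collision operator.

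\subsection{Organization of the paper}

Section \ref{s2} contains the linear tools. Conormal regularity is proved in Section \ref{s3}, and Theorem \ref{thm3} in Section \ref{s4}. Section \ref{s5} is devoted to Theorem \ref{thm1} and Corollary \ref{cor2}, and Section \ref{s6} to Theorem \ref{thm2}.

\section{Preliminaries}\label{s2}

\subsection{Coefficients and weak solutions}

We write $Y=\partial_t+v\cdot\nabla_x$ and $A_g=A[g(1-\hbar g)]$. Define the symmetric matrix $\cA(v)$ by $e\cdot\cA(v)e=\jv^\gamma(|e|^2+|v\times e|^2)$. We have
\[
e\cdot A[g]e=\int|v-v_*|^\gamma\,|(v-v_*)\times e|^2g(v_*)\,dv_*.
\]
Splitting the integrals at $|v-v_*|=\jv/2$ gives, for $g\ge0$,
\begin{equation}\label{coef}
A[g]\le CN_8(g)\cA,\qquad|\nabla_vA[g]|\le CN_8(g)\jv,\qquad0\le c[g]\le CN_8(g).
\end{equation}
If $\gamma\ge-2$, the first bound also holds with $\int\jv^2g$ in place of $N_8(g)$.

Conversely, let $g\ge\eps$ on a subset of $B_R$ of measure $\eps$. Discarding a thin tube around the line $v+\R e$, we get $A[g]\ge\lambda\cA$ with $\lambda=\lambda(\eps,R)>0$. It is standard that such a subset exists under the bounds of Corollary \ref{cor2}; see \cite{Sil17}. It also exists for $g(1-\hbar g)$ if $e^{-\omega\jv^2}\le g\le N\jv^{-8}$.

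\begin{definition}\label{def}
A \emph{solution} on $[0,T]$ is a continuous, rapidly decreasing function $f$ on $[0,T]\times\overline\Omega\times\R^3$, with $f\ge0$, $\hbar f\le1$ and $\nabla_vf$ square integrable on bounded sets, which satisfies \eqref{eq} in distributions, \eqref{sr} pointwise, and
\begin{equation}\label{nd}
A_f\ge\lambda\cA\qquad\text{for some }\lambda>0.
\end{equation}
\end{definition}

Equation \eqref{eq} can be written as $\cM_ff=c[f]f(1-\hbar f)$, where
\[
\cM_gu=Yu-\nabla_v\cdot(A_g\nabla_vu)+(1-2\hbar g)\,b[g]\cdot\nabla_vu.
\]

\begin{lemma}\label{energy}
Let $g\ge0$ be rapidly decreasing, with $\hbar g\le1$ and $A_g\ge\lambda\cA$. Let $\cM=\cM_g+b'\cdot\nabla_v$, where $b'$ is rapidly decreasing. Let $u$ be continuous on $[0,T]\times\overline\Omega\times\R^3$ and satisfy \eqref{sr}, with $\nabla_vu$ square integrable on bounded sets.
\begin{itemize}
\item[(i)] If $u_+\in L^2$, $u(0)\le0$, $\cM u$ is locally bounded, and $\cM u\le Ku$ in $\{u>0\}$ for a constant $K$, then $u\le0$.
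\item[(ii)] If $u$ is rapidly decreasing and $\cM u=G+\nabla_v\cdot\Psi$, then, with norms in $L^2(\Omega\times\R^3)$,
\[
\tfrac{d}{dt}\|\jv^4u\|^2\le C\big(\|\jv^4u\|^2+\|\jv^4G\|^2+\|\jv^6\Psi\|^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Test with $u_+m$, $m=1$, in (i), and with $um$, $m=\jv^8$, in (ii). This is justified by mollifying in $(t,x)$ and cutting off in $|v|$ and near $\partial\Omega$. Since $u$ is continuous, the last cutoff produces in the limit the boundary flux of $u_+^2m$ or $u^2m$, which vanishes by \eqref{sr}.

In the term with $b[g]\cdot\nabla_vu$ we integrate by parts. The other first order terms have rapidly decreasing coefficients. They are absorbed, as is $\Psi$, using $A_g\ge\lambda\jv^{-3}I$. By \eqref{coef}, derivatives of $m$ contribute at most $C\int u_+^2m$ or $C\int u^2m$. Derivatives of the velocity cutoff contribute a tail of the same integral. This gives (ii), and (i) follows from Gronwall's lemma.
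\end{proof}

\subsection{Flattening and reflecting}

Let $\sigma$ parametrize a piece of $\partial\Omega$, and set $\psi(x',x_3)=\sigma(x')+x_3\nu_{\sigma(x')}$. We evaluate $f$ at $(t,\psi(x),D\psi(x)v)$ and keep the notation $f(t,x,v)$. Then $y=x_3$, $w=v_3$, and \eqref{sr} says that $f$ is even in $w$ at $y=0$.

The metric $\mathsf g=D\psi^TD\psi$ satisfies $\mathsf g_{i3}=\delta_{i3}$. The transport operator becomes $Y-\Gamma(x)(v,v)\cdot\nabla_v$, where $\Gamma$ denotes the Christoffel symbols. The kernel of $A[\cdot]$ becomes
\[
\sqrt{\det\mathsf g}\;|z|_{\mathsf g}^{\gamma}\big(|z|_{\mathsf g}^2\,\mathsf g^{-1}-z\otimes z\big).
\]
We extend $\mathsf g$ evenly in $y$, and $f$ by $f(\xi,-y,-w)=f(\xi,y,w)$. The extension is continuous, so no measure appears on $\{y=0\}$. In a \emph{chart} $U\times\R^3$, with $U$ open in $(t,x)$, it is therefore a weak solution of
\begin{equation}\label{flat}
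\cL f:=Yf-A:D_v^2f-B\cdot\nabla_vf=c[f]f(1-\hbar f),
\end{equation}
where $A=A_f$ and $B=\Gamma(v,v)+\hbar(2fb[f]-b[f^2])$. Interior charts use Cartesian variables.

The metric is Lipschitz, while $\Gamma$ jumps at $y=0$. By a \emph{coefficient} we mean a polynomial in $v$, in $f$, in functions of $x$ that are smooth up to $\{y=0\}$ from each side, and in convolutions $K_x*f$, $K_x*f^2$. Here $K_x(z)$ is homogeneous in $z$ of a degree in $(-3,2]$, smooth for $z\ne0$, and smooth in $x$ from each side. The entries of $A$ and $B$, and $c[f]$, are coefficients.

\subsection{Interior estimates}

Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$, and let
\[
d_\ell(z,z_0)=|t-t_0|^{1/2}+|x-x_0-(t-t_0)v_0|^{1/3}+|v-v_0|.
\]
Degrees of polynomials are computed with weights $2,3,1$ for $t,x,v$. We fix $p=30$, and write $u\in S^p$ if $u,\nabla_vu,D_v^2u,Yu\in L^p$. We use two known estimates.

\smallskip
\noindent\textbf{(H)} \cite{PP,GIMV}. Let $u$ be a weak solution of $Yu=\nabla_v\cdot(A\nabla_vu)+B\cdot\nabla_vu+cu+G$ in $Q_1$, with $\Lambda^{-1}I\le A\le\Lambda I$ and $|B|,|c|\le\Lambda$. Then, with $\alpha>0$ and $C$ depending only on $\Lambda$,
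\[
\|u\|_{C^\alpha(Q_{1/2})}\le C(\|u\|_{L^1(Q_1)}+\|G\|_{L^\infty(Q_1)}).
\]

\noindent\textbf{(L)} \cite{BCM,DY}. There is $\eps_0>0$ such that, if $|A-I|\le\eps_0$ and $|B|\le1$, then
\[
\|u\|_{S^p(Q_{1/2})}\le C\big(\|u\|_{L^p(Q_1)}+\|Yu-A:D_v^2u-B\cdot\nabla_vu\|_{L^p(Q_1)}\big).
\]

If $\nabla_vA$ is bounded, (L) also applies to bounded weak solutions with a bounded source. Indeed, cut off $u$ and solve the resulting Cauchy problem in $S^q$, starting with $q=2$. The two solutions agree by the energy estimate, and the Sobolev embedding for $\nabla_vu$ raises $q$ to $p$ in finitely many steps.

The next lemma is the usual pointwise iteration, as in \cite{Caf}.

\begin{lemma}\label{camp}
Let $x,v\in\R^n$ with $n\le3$, and let $s>0$ be a non-integer. Let $u$ be continuous, $|u|\le1$, and $Yu-\Delta_vu=G$ in $Q_1$. Assume that $|Q_r|^{-1/p}\|G\|_{L^p(Q_r)}\le r^{s-2}$ for all $r\le1$. Then there is a polynomial $P$ of degree less than $s$, with $YP=\Delta_vP$ and coefficients bounded by $C$, such that $|u-P|\le Cr^s$ in $Q_r$ for all $r\le1$.
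\end{lemma}

\begin{proof}
Suppose $|u-P_j|\le Kr^s$ in $Q_r$, where $r=\theta^j$ and $YP_j=\Delta_vP_j$. The convolution of $G1_{Q_r}$ with Kolmogorov's fundamental solution is bounded by $Cr^s$, since $p>2n+1$. Subtracting it from $u-P_j$ leaves a solution of the homogeneous equation. Its Taylor polynomial of degree $\lfloor s\rfloor$ is also a solution, and we add it to $P_j$. In $Q_{\theta r}$ we get
\[
|u-P_{j+1}|\le C(K+1)\theta^{\lfloor s\rfloor+1}r^s+Cr^s\le K(\theta r)^s,
\]
if we fix first $\theta$ small and then $K$ large. The $P_j$ converge to the desired $P$.
\end{proof}

\section{Conormal regularity}\label{s3}

In this section and the next, $f$ is a solution, and we work in a chart. We write $u\in L^q_*$ if $\jv^ku\in L^q(U'\times\R^3)$ for all $k$ and all $U'\Subset U$. We write $u\in S_*$ if $u,\nabla_vu,D_v^2u,Yu\in L^p_*$. All statements are quantitative: each seminorm in a conclusion is controlled by finitely many seminorms in the hypotheses.

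\begin{lemma}\label{lin}
\begin{itemize}
\item[(i)] We have $f\in S_*$. If $f(0)$ is admissible and we set $f(t)=f(0)$ for $t<0$, this also holds across $t=0$.
\item[(ii)] If $u\in S^p_{\rm loc}$ and $u,\cL u\in L^p_*$, then $u\in S_*$.
\item[(iii)] If $u\in S_*$, then $u,\nabla_vu\in L^\infty_*$. Moreover, for all $k$ and $d_\ell=d_\ell(z,z_0)\le1$, locally in $(t,x)$,
\begin{align*}
|u(z)-u(z_0)-\nabla_vu(z_0)\cdot(v-v_0)|&\le C_k\jo^{-k}d_\ell^{23/15},\\
|\nabla_vu(z)-\nabla_vu(z_0)|&\le C_k\jo^{-k}d_\ell^{8/15}.
\end{align*}
In particular, $\jv^ku$ is H\"older continuous in the Euclidean sense with exponent $\sigma_0=\frac{23}{45}>\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $z_0$, let $\Theta=A(z_0)^{1/2}$, $r=\eps\jo^{-n_0}$, and
\begin{equation}\label{cyl}
\Phi(t,x,v)=(t_0+r^2t,\ x_0+r^2tv_0+r^3\Theta x,\ v_0+r\Theta v).
\end{equation}
Composition with $\Phi$ preserves the form of \eqref{flat}. It replaces $A$ by $\Theta^{-1}A\Theta^{-1}$, multiplies drifts by $r\Theta^{-1}$, and multiplies the source by $r^2$.

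By \eqref{coef} and \eqref{nd}, $A$ is comparable to the matrix $\cA$ written in the chart. The latter is Lipschitz, and its inverse and its Lipschitz constant grow polynomially in $v$. Hence, for $n_0$ large and $\eps$ small, the new matrix is elliptic in $Q_1$ with constants independent of $z_0$. Also, the new drifts are bounded by $1$, and $\Phi(Q_1)$ lies in the chart.

By (H), $\jv^kf$ is H\"older continuous for every $k$, with one fixed exponent. So $A$ is H\"older continuous with a constant growing polynomially in $v$. After increasing $n_0$ and decreasing $\eps$ we have $|\Theta^{-1}A\Theta^{-1}-I|\le\eps_0$ in $Q_1$, and (L) applies. We can cover $U'\times\R^3$ by sets $\Phi(Q_{1/2})$ in such a way that the overlap of the sets $\Phi(Q_1)$ grows polynomially. Summing gives (i) and (ii). For $t<0$, the extended function solves \eqref{flat} with an additional source in $L^\infty_*$, so the same argument applies across $t=0$.

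For (iii), apply Lemma \ref{camp} at every point, on cylinders of polynomially small size, with $s=2-14/p=23/15$.
\end{proof}

In a boundary chart we consider the commuting vector fields
\[
Z\in\{\partial_t,\ \partial_{x_1},\ \partial_{x_2},\ \partial_{v_1},\ \partial_{v_2},\ y\partial_y,\ w\partial_w\}.
\]

\begin{proposition}\label{tang}
We have $Z^\alpha f\in S_*$ for every multi-index $\alpha$. In an interior chart, every derivative of $f$ belongs to $S_*$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} We record how the fields act. They preserve the class of functions of $x$ that are smooth from each side. For the convolutions,
\[
Z(K_x*F)=K_x*ZF+\widetilde K_x*F,
\]
where $\widetilde K_x$ is a kernel of the same type. For $Z=w\partial_w$ this follows by dilating $w$ and $w_*$ together, and $\widetilde K=K+z_3\partial_{z_3}K$. The commutator $[Z,Y]$ vanishes for the first three fields. It equals $\partial_{x_i}$ for $\partial_{v_i}$, and for the last two it equals, up to sign,
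\[
w\partial_y=Y-\partial_t-v'\cdot\nabla_{x'}.
\]

Assume by induction that $Z^\alpha f\in S_*$ for $|\alpha|\le m$. Then, for such $\alpha$, $\cL Z^\alpha f$ is a finite sum of terms
\begin{equation}\label{terms}
\theta\,Z^\beta f\ \ (|\beta|\le m)\qquad\text{and}\qquad\theta\,\mathcal DZ^\beta f\ \ (|\beta|<m),
\end{equation}
where $\mathcal D\in\{Y,\nabla_v,D_v^2\}$ and $\theta$ is a product of $Z$-derivatives of coefficients, each of order at most $m$.

\textbf{Step 2:} Fix a field $Z$, and let $\delta_hu=u\circ e^{hZ}-u$. We treat $\partial_t,\partial_{x_1},\partial_{x_2}$ first. When we come to the other fields, we therefore already know that $\partial_tu$, $\nabla_{x'}u$ and $w\partial_yu$ belong to $L^p_*$ for $u=Z^\alpha f$, $|\alpha|\le m$. We claim that, for $0<\sigma\le1$,
\begin{equation}\label{claim}
\delta_hZ^\alpha f=O(|h|^\sigma)\text{ in }L^\infty_*\ \ \forall|\alpha|\le m
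\quad\Longrightarrow\quad
\delta_hZ^\alpha f=O(|h|^\sigma)\text{ in }S_*\ \ \forall|\alpha|\le m.
\end{equation}

Indeed, the hypothesis gives $|\delta_h\theta|\le C\jv^C|h|^\sigma$. For $|\beta|<m$, Step 1 shows that $Z\mathcal DZ^\beta f\in L^p_*$. So the increments of the terms \eqref{terms} are $O(|h|^\sigma)$ in $L^p_*$.

The difference $\cL\delta_hu-\delta_h\cL u$ consists of increments of $A$ and $B$ multiplying $D_v^2u$ and $\nabla_vu$. For the last four fields it also contains $O(|h|)$ multiples of $D_v^2u$, $\nabla_vu$, $\nabla_{x'}u$ and $w\partial_yu$, with polynomially bounded factors. All these terms are $O(|h|^\sigma)$ in $L^p_*$, and Lemma \ref{lin}(ii) proves \eqref{claim}.

\textbf{Step 3:} By Lemma \ref{lin}(iii), the hypothesis of \eqref{claim} holds with $\sigma=\sigma_0$. Applying Lemma \ref{lin}(iii) to the conclusion gives $\delta_h^2Z^\alpha f=O(|h|^{2\sigma_0})$ in $L^\infty_*$. Since $2\sigma_0>1$, it follows that $\delta_hZ^\alpha f=O(|h|)$ in $L^\infty_*$. Now \eqref{claim} with $\sigma=1$ yields $ZZ^\alpha f\in S_*$, which completes the induction.

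In an interior chart the same proof works with the fields $\partial_t,\partial_{x_i},\partial_{v_i}$.
\end{proof}

\section{Expansion at the grazing set}\label{s4}

From now on $y\ge0$. Let $a_0(\xi)=A^{33}(\xi,0,0)$. This function is smooth, and its derivatives and its inverse grow polynomially. With $L_0=w\partial_y-a_0\partial_w^2$, equation \eqref{flat} becomes
\begin{equation}\label{1d}
L_0f=H:=(A^{33}-a_0)\partial_w^2f+\sum_{l\le1,\ |\alpha|\le2}\theta_{l,\alpha}\,\partial_w^l\partial_\xi^\alpha f,
\end{equation}
where the $\theta_{l,\alpha}$ are coefficients.

\subsection{Differentiable expansions}

We write $R\in\cR^s$ if, for all $s'<s$ and all $\alpha,j,l$,
\[
|\partial_\xi^\alpha(y\partial_y)^j\partial_w^lR|\le C\langle v'\rangle^C\varrho^{s'-l}\qquad\text{for }|w|\le1,\ y>0,
\]
locally uniformly in $(t,x)$ up to $y=0$. We write $g\in\cE^s$ if $g=P+R$, where $R\in\cR^s$ and $P$ is a polynomial in $(y,w)$ of degree less than $s$. The coefficients of $P$ are required to be smooth in $\xi$, with polynomially bounded derivatives. The subscript $*$ means that polynomial growth in $v'$ is replaced by rapid decay.

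\begin{lemma}\label{r0}
We have $f\in\cR^0_*$, and all coefficients belong to $\cR^0$.
\end{lemma}

\begin{proof}
Let $W=y^{1/3}\partial_w$. We show by induction on $l$ that $W^lZ^\alpha f\in L^\infty_*$ for all $\alpha$. For $l\le1$ this follows from Proposition \ref{tang}. In the region $|w|\ge y^{1/3}$ it holds for all $l$, because $w^l\partial_w^l$ is a polynomial in $w\partial_w$.

In the region $|w|\le y^{1/3}$, we use \eqref{1d} in the form
\[
W^2f=(A^{33})^{-1}\Big(wy^{-1/3}\,y\partial_yf-y^{2/3}\sum\theta_{l,\alpha}\partial_w^l\partial_\xi^\alpha f\Big).
\]
The factor $wy^{-1/3}$ has bounded $W$- and $Z$-derivatives there, and $W$ commutes with convolution in $v$. Applying $W^{l-2}Z^\alpha$ leaves at most $l-1$ factors $W$ on the right, which closes the induction.

For $f$ and for the coefficients, each $\partial_w$ therefore costs at most a factor $\min(y^{-1/3},|w|^{-1})\le2/\varrho$.
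\end{proof}

\begin{lemma}\label{interp}
Let $g\in\cR^0$, and let $s>0$ be a non-integer. Assume that for each $\xi$ there is a polynomial $P_\xi(y,w)$ of degree less than $s$ with $|g-P_\xi|\le C\langle v'\rangle^C\varrho^{s'}$ for all $s'<s$. Then $g\in\cE^s$. The same holds with rapid decay.
\end{lemma}

\begin{proof}
We use the Landau--Kolmogorov inequality on unit boxes: if a function is $O(r^a)$, and each of its derivatives is $O(r^{-b})$ with $b$ fixed, then each derivative is $O(r^{a'})$ for every $a'<a$.

Choose finitely many points $(y_i,w_i)$, with $y_i>0$, at which interpolation by polynomials of degree less than $s$ is uniquely solvable. Let $p^r_{jl}(\xi)$ be the coefficients of the polynomial that interpolates $g$ at the points $(r^3y_i,rw_i)$. They converge to the coefficients of $P_\xi$ at a power rate as $r\to0$, and all their $\xi$-derivatives are $O(r^{-s-1})$. Hence each derivative of $p^r_{jl}-p^{r/2}_{jl}$ is bounded by a positive power of $r$. Summing over dyadic $r$ shows that $P_\xi$ is smooth in $\xi$.

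Now $R=g-P_\xi\in\cR^0$. Near a point where $\varrho=r$, apply the inequality to $R$ in the variables $(\xi,\log y,4w/r)$. On a unit box in these variables $\varrho$ is comparable to $r$, and we obtain $R\in\cR^s$. The weights in $v'$ are essentially constant on each box, so they are carried along.
\end{proof}

\begin{lemma}\label{model}
Let $s\in(2,6)$ be a non-integer, and assume that $H\in\cE_*^{s-2}$. Then
\[
f=P+\tau(\xi)\cT(a_0y,w)+R,\qquad R\in\cR^s_*,\qquad\partial_yR\in\cR_*^{s-3}.
\]
Here $P$ is a polynomial of degree less than $s$, and $\tau=0$ if $s<5$. Both $\tau$ and the coefficients of $P$ are smooth, with rapidly decreasing derivatives.
\end{lemma}

\begin{proof}
Write $H=P_H+R_H$. The polynomial $P_H$ is a combination of $1,w,w^2$ and, if $s>5$, of $w^3$ and $y$. We have
\begin{gather*}
L_0w^2=-2a_0,\qquad L_0y=w,\qquad L_0(yw)=w^2,\\
L_0(yw^2)=w^3-2a_0y,\qquad L_0\big(\cT(a_0y,w)\big)=a_0w^3.
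\end{gather*}
All five functions are even in $w$ at $y=0$. Subtracting a combination of them from $f$, with coefficients smooth in $\xi$, we obtain a function $u\in\cR^0_*$ that is even in $w$ at $y=0$ and solves $L_0u=R_H$.

Fix $\xi$, and extend $u$ by $u(-y,-w)=u(y,w)$. The extension solves $L_0u=O((|w|+|y|^{1/3})^{s'-2})$ near the origin, for every $s'<s$. The substitution $y\mapsto a_0y$ reduces to the case $a_0=1$, at the cost of a power of $\langle v'\rangle$.

Lemma \ref{camp}, with $n=1$ and applied to a function independent of time, gives a polynomial expansion of $u$ of order $s'$. The polynomial is annihilated by $L_0$. By Lemma \ref{interp} the remainder $R$ lies in $\cR^s_*$, and $L_0R=R_H$. Finally, $\partial_yR\in\cR^{s-3}_*$, as we see by writing
\[
\partial_yR=\frac{a_0\partial_w^2R+R_H}{w}\ \text{ where }|w|\ge y^{1/3},\qquad\partial_yR=\frac{y\partial_yR}{y}\ \text{ elsewhere}.\qedhere
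\]
\end{proof}

\subsection{Boundary regularity}

\begin{proof}[Proof of Theorem \ref{thm3}]
Interior smoothness is contained in Proposition \ref{tang}, so we work in a boundary chart.

\textbf{Step 1:} By Lemma \ref{lin}(iii), $f$ is $C^{1/2}$ in $y$ and $C^{1,1/2}$ in $w$, with rapid decay. The same holds for the coefficients, with polynomial growth. By Lemmas \ref{r0} and \ref{interp}, $f\in\cE^{3/2}_*$ and the coefficients are in $\cE^{3/2}$.

Notice that $\partial_w$ maps $\cE^s$ to $\cE^{s-1}$, that $\partial_\xi$ preserves $\cE^s$, and that $A^{33}-a_0\in\cR^1$. Hence \eqref{1d} shows that, for $s,\sigma\ge3/2$,
\begin{equation}\label{rule}
f\in\cE^s_*\ \text{ and coefficients in }\cE^\sigma\quad\Longrightarrow\quad H\in\cE_*^{\min(s-1,\sigma)}.
\end{equation}
Two applications of \eqref{rule} and Lemma \ref{model} give first $f\in\cE_*^{5/2}$, and then $f\in\cE^{7/2}_*$ and $\partial_yf\in\cE_*^{1/2}$.

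\textbf{Step 2:} We claim that $\partial_yf$ and $\partial_w^3f$ are H\"older continuous in $(y,w)$ up to $y=0$, with rapid decay in $v$.

By Step 1, their oscillation in $\{\varrho\le2r\}$ is $O(r^{1/4})$. In $\{\varrho\ge r\}$ they are $C^{1/2}$, with norm $O(r^{-C})$. Where $y^{1/3}\ge r/2$, this follows from the bounds on $W^lZ^\alpha f$. Where $|w|\ge r/2$, we express $\partial_w^l$ through $w\partial_w$, and $\partial_yf$ through \eqref{1d}, and use that all $Z^\alpha f$ are $C^{1/2}$. To compare two points, take $r$ to be a small power of their distance. This proves the claim.

The coefficients inherit this regularity, with polynomial growth. By Taylor's formula and Lemma \ref{interp}, they belong to $\cE^{3+\delta}$ for some $\delta\in(0,\frac12)$. Now \eqref{rule} and Lemma \ref{model} give $f\in\cE_*^{9/2}$, and one more application gives
\begin{equation}\label{final}
f=P+\tau\cT(a_0y,w)+R,\qquad R\in\cR_*^{5+\delta},\qquad\partial_yR\in\cR_*^{2+\delta}.
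\end{equation}
This proves \eqref{exp}, with $\delta/2$ in place of $\delta$.

\textbf{Step 3:} By \eqref{final} and the homogeneity of $\cT$, we have
\[
\partial_\xi^\alpha\partial_w^lf\in L^\infty_*\ \ (l\le5),\qquad\partial_\xi^\alpha\partial_w^l\partial_yf\in L^\infty_*\ \ (l\le2).
\]
For $|w|\ge1$, these bounds follow directly from Proposition \ref{tang} and \eqref{1d}. They imply that $\partial_\xi^\alpha\partial_yH\in L^\infty_*$.

Where $|w|\ge y^{1/3}$, we now differentiate \eqref{1d} in $y$. Where $|w|\le y^{1/3}$, we use \eqref{final} and $\partial_y^2P=0$. In both regions,
\[
|\partial_\xi^\alpha\partial_y^2f|\le C_k\jv^{-k}\varrho^{-1}\le C_k\jv^{-k}y^{-1/3}.
\]
So all second derivatives of $\jv^k\partial_t^mf$ are $O(y^{-1/3})$, and its gradient is $C^{2/3}$. The change back to Cartesian variables is smooth up to $y=0$ and linear in $v$, and \eqref{main} follows.
\end{proof}

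\section{Existence, uniqueness and continuation}\label{s5}

We use two barriers, which are radial in $v$ and therefore satisfy \eqref{sr}. If $N_8(g)\le N$, then \eqref{coef} gives, with $K_k=C_kN$ and $K=CN$,
\begin{equation}\label{bar}
\cM_g\big(e^{K_kt}\jv^{-k}\big)\ge c[g]\,e^{K_kt}\jv^{-k},\qquad\cM_g\exp\big(-\omega e^{Kt}\jv^2\big)\le0.
\end{equation}
For the second inequality we drop the term containing $v\cdot A_gv$, which has the right sign. If $\hbar=0$, then $\cM_g=Y-A[g]:D_v^2$, and this inequality only requires $|A[g]|\le CN\jv^2$.

\subsection{Local well-posedness}

\begin{proposition}\label{local}
Let $f_0$ be admissible and $T=c/N_8(f_0)$, with $c>0$ small. There is a solution $f$ on $[0,T]$ with $f(0)=f_0$,
\[
N_k(f)\le C_kN_k(f_0)\ \ (k\ge8),\qquad f\ge e^{-C\omega\jv^2}.
\]
Every solution $\tilde f$ on $[0,T']$, $T'\le T$, satisfies
\begin{equation}\label{stab}
\|\jv^4(\tilde f-f)(t)\|_{L^2}\le C\|\jv^4(\tilde f(0)-f_0)\|_{L^2},
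\end{equation}
where $C$ depends on $\tilde f$ only through its ellipticity constant and finitely many $N_k(\tilde f)$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} Let $N=2N_8(f_0)$, and choose $T$ with $e^{K_8T}=2$. Let $\mathcal K$ be the set of continuous functions $g$ on $[0,T]\times\overline\Omega\times\R^3$ such that $\hbar g\le1$ and
\[
\exp(-\omega e^{Kt}\jv^2)\le g\le N_k(f_0)e^{K_kt}\jv^{-k}\qquad\text{for all }k\ge8.
\]
It is convex, closed in the uniform norm, and contains $f_0$. Moreover, $A_g\ge\lambda\cA$ uniformly on $\mathcal K$. For $g\in\mathcal K$ we solve the linear problem
\begin{equation}\label{linprob}
\cM_gu=c[g]\,g\,(1-\hbar u),\qquad u(0)=f_0,\qquad u\text{ satisfies \eqref{sr}}.
\end{equation}

Take as test functions the smooth functions that satisfy \eqref{sr} and vanish for $t=T$ and for large $|v|$. After multiplying $u$ by $e^{-Ct}$, the computation in Lemma \ref{energy} shows that the weak formulation is coercive on them. Lions' projection theorem \cite{Lio} gives a weak solution with $u,A_g^{1/2}\nabla_vu\in L^2$.

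Extend $u$ by $f_0$ and $g$ by $g(0)$ to $t<0$, and reflect in each boundary chart. The sum of a test function and its mirror image satisfies \eqref{sr}. Hence the extension is a local weak solution, with a locally bounded source. By (H), $u$ is H\"older continuous on bounded subsets of $[0,T]\times\overline\Omega\times\R^3$, and \eqref{sr} holds pointwise.

Lemma \ref{energy}(i) gives uniqueness for \eqref{linprob}, as well as $u\ge0$ and $\hbar u\le1$. Together with \eqref{bar}, it gives $u\in\mathcal K$. By (H) and the uniform decay, the image of the map $g\mapsto u$ is relatively compact. By uniqueness and the energy bound, this map is continuous. Schauder's theorem provides a fixed point $f$.

\textbf{Step 2:} By Lemma \ref{lin}, $\nabla_vf$ is rapidly decreasing, uniformly down to $t=0$. We may assume $T'<T$. The difference $u=\tilde f-f$ solves
\[
Yu-\nabla_v\cdot(A_{\tilde f}\nabla_vu)+b[\tilde f]\cdot\nabla_vu=c[\tilde f]u+\nabla_v\cdot\Psi,
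\]
where
\[
\Psi=(A_{\tilde f}-A_f)\nabla_vf-b[u]f(1-\hbar f)+\hbar\,b[\tilde f](\tilde f+f)u.
\]
Each term of $\Psi$ has a rapidly decreasing factor, and the kernels are locally integrable and grow at most quadratically. Hence $\|\jv^6\Psi\|_{L^2_v}\le C\|\jv^4u\|_{L^2_v}$ for each $(t,x)$. Lemma \ref{energy}(ii) gives \eqref{stab}.
\end{proof}

\subsection{Decay estimates}

Without boundaries, part (a) below goes back to \cite{CSS} and part (c) to \cite{GH1,GHS}. In (a), the curvature forces us to use cylinders that shrink with $|v|$. We compensate for this with moments integrated in $x$, in the spirit of \cite{FRW,OS}.

\begin{proposition}\label{decay}
Let $f$ be a solution on $[0,T]$. Then each $N_k(f)$ is bounded in terms of $T$, $\Omega$, $\gamma$, finitely many $N_j(f(0))$, and:
\begin{itemize}
\item[(a)] $\lambda$ and $E=\sup_{t,x}\int\jv^2f\,dv$, if $-2<\gamma\le0$;
\item[(b)] $\sup f$ and $\sup_{t,x}\int f\,dv$, if $-3<\gamma\le-2$;
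\item[(c)] $\sup f$, if $\gamma=-3$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{bar} and Lemma \ref{energy}(i), it is enough to bound $N_8(f)$. The same barrier and the continuity of $t\mapsto N_8(f(t))$ give $N_8(f(t))\le2N_8(f(0))$ for $t\le t_*=c/N_8(f(0))$. Let $M=\max(1,\sup f)$.

(a) Let $\phi=\jv^k$ with $k\ge2$. The boundary flux of $f\phi$ vanishes. Symmetrizing the first order term in $(v,v_*)$, and using $0<\gamma+2\le2$, we find
\[
\frac d{dt}\iint f\phi\le C_k\iiint f(v)f(v_*)|v-v_*|^{\gamma+2}\big(\jv^{k-2}+\langle v_*\rangle^{k-2}\big)\le C_kE\iint f\phi.
\]
So $\iint f\jv^k\,dx\,dv\le C_k$ on $[0,T]$. Next, $\lambda\cA\le A[f]\le CE\cA$, and interpolation between $L^1_v$ and $L^\infty_v$ gives
\[
c[f]\le CM^{-\gamma/3},\qquad|b[f]|\le C\jv M^{-\gamma/6}.
\]

For $t_0\ge t_*$, we use \eqref{cyl} with $r=\eps M^{\gamma/6}\jo^{-n_0}$. The rescaled equation satisfies the assumptions of (H), with $G=0$ and $\Lambda$ independent of $M$ and $z_0$. Thus $f(z_0)$ is at most $C$ times the average of $f$ over $\Phi(Q_1)$. We bound this average either by $E$ or by the moments:
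\begin{align*}
f(z_0)&\le C_k\jo^{C}\min\big(r^{-3},\,r^{-12}\jo^{-k}\big)\\
&\le C_k\jo^{C'}M^{-\gamma/2}\min\big(1,\,M^3\jo^{-k}\big),
\end{align*}
where $C'$ does not depend on $k$.

Fix $\vartheta\in(0,1)$ with $q:=3\vartheta-\gamma/2<1$, and then $k$ with $k\vartheta\ge C'+8$. Since $\min(1,X)\le X^\vartheta$, we get $N_8(f)\le CM^q$. As $M\le1+N_8(f)$, this bounds $N_8(f)$.

(b) Here $A[f]$ and $c[f]$ are bounded by the given quantities, so a multiple of $e^{Ct}\jv^{-8}$ is a barrier.

(c) Let $R(t)=R_0e^{KMt}$, and let $S_\ell=2M\langle v/(\ell R(t))\rangle^{-8}$ for $\ell\ge1$. Choose $R_0$ so that $f(0)\le S_1(0)$. We claim that, for a large universal $K$,
\[
f\le S_{2\ell}\quad\Longrightarrow\quad f\le S_\ell.
\]

If $f\le S_{2\ell}$, then $|A_f|\le CM(\ell R)^2$ and $|\nabla_vA_f|+|b[f]|\le CM\ell R$. Also $c[f]\le8\pi M$. In $\{f>S_\ell\}$ we have $S_\ell<M$, so that $|v|\ge c\ell R$ and $\partial_tS_\ell\ge cKMS_\ell$. There,
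\[
\cM_fS_\ell\ge(cK-C)MS_\ell\ge8\pi MS_\ell,
\]
and Lemma \ref{energy}(i) proves the claim. Since $f\le S_{2^j}$ for large $j$, we conclude that $f\le S_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor2}]
Corollary \ref{cor2} follows from Proposition \ref{decay}(a), Theorem \ref{thm3}, and the lower bound for $A[f]$ in Section \ref{s2}.

By Theorem \ref{thm3}, the solution of Proposition \ref{local} has the stated regularity, and $f(t)$ is admissible for $0<t<T$. Restarting, we obtain a unique maximal solution. If $T_*<\infty$, then $N_8(f(t))\to\infty$ as $t\to T_*$.

Suppose now that $T_*<\infty$ and that the quantity in (a), (b) or (c) is finite. In case (a), $|A[f]|\le CE\jv^2$. The second barrier in \eqref{bar} then gives a Gaussian lower bound, and hence \eqref{nd}, uniformly on $[0,T_*)$. In case (c), comparison gives $f\le\|f_0\|_{L^\infty}\exp(8\pi\int_0^t\|f\|_{L^\infty})$, so $f$ is bounded. In all three cases, Proposition \ref{decay} bounds $N_8(f)$ on $[0,T_*)$, a contradiction.
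\end{proof}

\section{Generic loss of smoothness}\label{s6}

Fix $x_0\in\partial\Omega$, and choose Cartesian coordinates with $\nu_{x_0}=e_3$, so that $v=(v',w)$. Let $\kappa=-D\nu$ be the second fundamental form at $x_0$. For a function $F(v)$ that is even in $w$, define
\[
\cB F=(\kappa v'\cdot v')\frac{\partial_wF}{w}-\kappa v'\cdot\nabla_{v'}F,\qquad
\cJ(F)=\frac{d}{d\eps}\Big|_{\eps=0}Q(F+\eps\,\cB F)(0).
\]
The operator $\cB$ annihilates radial functions, and $\cB F(0,w)=0$.

\begin{lemma}\label{formula}
Let $f$ be a solution, let $0<t<T$, and let $F=f(t,x_0,\cdot)$. At the grazing point $(t,x_0,v=0)$, the coefficient $\tau$ in \eqref{exp} is given by $2a_0^2\,\tau=\cJ(F)$.
\end{lemma}

\begin{proof}
Let $D(v)=\partial_{x_3}f(t,x_0,v)$. Differentiating \eqref{sr} at $x_0$ in the tangential direction $v'$, we find that the odd part in $w$ of $v'\cdot\nabla_{x'}f$ equals $-w\,\cB F$. The equation holds up to the boundary, where $\partial_tf$ and $Q(f)$ are even in $w$. So $v\cdot\nabla_xf$ is even as well, and therefore
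\begin{equation}\label{even}
\text{the even part of }D\text{ in }w\text{ equals }\cB F.
\end{equation}

On the normal segment $x=x_0+ye_3$, Cartesian and flattened variables differ only by a linear map of $v'$ that is smooth in $y$. So we may use \eqref{final} at $v'=0$. By \eqref{tricomi},
\[
\partial_y\cT(0,w)=w^2+20c_1w|w|,\qquad\partial_w^2\cT(y,0)=0.
\]
Since $\cB F(0,w)=0$, \eqref{even} gives $p_{10}=0$ and $p_{12}=-a_0\tau$, at all times. Consequently, at $v=0$,
\[
\partial_tf=\partial_tp_{00}+o(y),\qquad\partial_w^2f=2p_{02}-2a_0\tau y+o(y).
\]

At $v=0$ the equation reads $\partial_tf=Q(f)$. We write $Q$ in non-divergence form and differentiate at $y=0$. The left-hand side gives $0$, and the derivative of $\partial_w^2f$ contributes $-2a_0^2\tau$.

The terms $A^{i3}\partial_{v_i}\partial_wf$ $(i\le2)$ and $B^3\partial_wf$ are $O(y^2)$, because both factors vanish at $y=0$ by symmetry. All other terms involve either tangential derivatives of $D$ at $v=0$, or integrals of $D$ against functions that are even in $w$. By \eqref{even}, we may replace $D$ by $\cB F$ in them. As $\partial_w^2\cB F(0)=0$, their sum is $\cJ(F)$.
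\end{proof}

\begin{lemma}\label{initial}
Let $f_0$ be admissible and smooth, with rapidly decreasing derivatives. Then $\cJ(f(t,x_0,\cdot))\to\cJ(f_0(x_0,\cdot))$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $F_t=f(t,x_0,\cdot)$. By Lemma \ref{lin}, which applies across $t=0$, the $F_t$ are bounded in $C^{1,1/2}$ with rapid decay, and they converge to $F_0$ in $C^1$. Since $\partial_wF_t$ vanishes at $w=0$,
\[
|\cB F_t|\le C_k\jv^{-k}\big(|v'|^2|w|^{-1/2}+|v'|\big).
\]
So the integrals in $\cJ(F_t)$ converge, by dominated convergence. The local terms depend only on the derivatives of $F_t$ at $0$ of order at most two. It remains to show that $D^2F_t(0)\to D^2F_0(0)$.

We work in a reflected chart, at $z_1=(t_1,x_0,0)$ with $t_1>0$ small. The function $u=f-f_0$, extended by zero to $t<0$, lies in $S_*$. For $t>0$ it solves
\[
Yu-A:D_v^2u=h:=A:D_v^2f_0+B\cdot\nabla_vf+c[f]f(1-\hbar f)-v\cdot\nabla_xf_0.
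\]
The discontinuous terms $\Gamma(v,v)\cdot\nabla_vf$ and $v\cdot\nabla_xf_0$ are $O(|v|)$. So Lemma \ref{lin}(iii) gives, uniformly in $t_1$,
\[
|h(z)-h(z_1)|\le Cd_\ell(z,z_1)^{1/2},\qquad|A(z)-A(z_1)|\le Cd_\ell(z,z_1).
\]

The function $\tilde u=u-h(z_1)t_+$ solves
\[
Y\tilde u-A(z_1):D_v^2\tilde u=(h-h(z_1))1_{t>0}+(A-A(z_1)):D_v^2u.
\]
On the cylinder of radius $r$ at $z_1$, the averaged $L^p$ norm of the right-hand side is at most $C(r^{1/2}+r^{1-14/p})\le Cr^{1/2}$. By Lemma \ref{camp}, $\tilde u=P+O(r^{5/2})$ there, with $P$ of degree two.

Take $r=2\sqrt{t_1}$. On a fixed portion of this cylinder we have $t<0$, and so $\tilde u=0$. Hence $|P|\le Cr^{5/2}$ on the whole cylinder, and $|D_v^2u(z_1)|=|D_v^2P|\le Ct_1^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $x_0\in\partial\Omega$ at maximal distance from a fixed point of $\Omega$, so that $\kappa$ is positive definite. If $\cJ(f_0(x_0,\cdot))\ne0$, then Lemmas \ref{formula} and \ref{initial} give $\tau\ne0$ at $(t,x_0,0)$ for all small $t>0$. By \eqref{exp} and \eqref{tricomi}, the expansion of $f$ then contains nonzero multiples of $|w|^5$ and $y^{5/3}$. This is the asserted failure of regularity.

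We now exhibit such a datum. Extend $\nu$ smoothly to $\overline\Omega$, let $\zeta\ge0$ be a smooth cutoff equal to $1$ near $0$, and set
\[
f_0^*=\mu+\eps\,(v\cdot\nu_x)^2\zeta(|v|/\delta).
\]
This is admissible for small $\eps,\delta>0$. For $F=f_0^*(x_0,\cdot)$ we have $\cB F=2\eps(\kappa v'\cdot v')\zeta(|v|/\delta)$, and thus
\[
\cJ(F)=4\eps\sum_{i,j\le2}A_F^{ij}(0)\kappa_{ij}+O(\eps\delta^2)>0
\]
if $\delta$ is small.

The map $f_0\mapsto\cJ(f_0(x_0,\cdot))$ is a continuous polynomial on the convex set of smooth admissible data. On a segment ending at $f_0^*$ it has finitely many zeros. So it is nonzero on an open and dense set.

Finally, let $f_0^j=\mu+\chi_j(x)(f_0^*-\mu)$, where $\chi_j\in C_c^\infty(\Omega)$, $0\le\chi_j\le1$ and $\chi_j\to1$ pointwise. By Proposition \ref{local}, the solutions $f^j$ exist on a common interval, with uniform bounds, and they converge in $L^2$ to the solution $f^*$ with datum $f_0^*$.

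Fix a small $t>0$ with $\cJ(f^*(t,x_0,\cdot))\ne0$. By Theorem \ref{thm3}, $f^j(t,x_0,\cdot)\to f^*(t,x_0,\cdot)$ in $C^4$, with any polynomial weight. Hence $\cJ(f^j(t,x_0,\cdot))\ne0$ for large $j$, and Lemma \ref{formula} concludes the proof.
\end{proof}

\end{document}
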